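# The global attractor of Wright's equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The conjectures of Wright and Jones, both now proved, concern the slowly oscillating solutions of $\dot x(t)=-\alpha(e^{x(t-1)}-1)$. Bánhelyi, Csendes, Krisztin and Neumaier conjectured a description of the whole long-term dynamics: for every $\alpha>0$, the global attractor is the closure of the unstable set of $0$. We prove this conjecture. We show that there are exactly $n$ periodic orbits when $0$ has $n$ pairs of unstable characteristic roots, and that all rapidly oscillating periodic orbits are hyperbolic. In particular, their branches have no folds. The main step is to prove that $\alpha$ times the period of the slowly oscillating periodic solution increases strictly with $\alpha$.

## 1. Introduction

This paper is about Wright's equation
$$\dot x(t)=-\alpha\left(e^{x(t-1)}-1\right),\qquad \alpha>0. \tag{1.1}$$
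Its solutions define a semiflow $\Phi(t,\varphi)=x_t^\varphi$ on $C=C([-1,0],\mathbb R)$, where $x_t(s)=x(t+s)$. The semiflow has a global attractor $\mathcal A$, which consists of the segments of the bounded solutions defined on $\mathbb R$.

The only equilibrium is $0$. A pair of its characteristic roots crosses the imaginary axis at each of the values $\alpha_k=\pi/2+2k\pi$, $k\ge0$. Let $n=n(\alpha)$ be the number of indices $k$ with $\alpha_k<\alpha$. Then $0$ has a $2n$-dimensional local unstable manifold, whose forward extension we denote by $\mathcal W^u(0)$. The unstable set $\mathcal W^u(\mathcal O)$ of a periodic orbit $\mathcal O$ consists of the segments of the solutions that approach $\mathcal O$ as $t\to-\infty$. Periodic solutions are always assumed to be nonconstant.

A basic question for the equations $\dot x(t)=-\mu x(t)+f(x(t-1))$ with monotone $f$ is whether the unstable sets of the equilibria account for the whole attractor; see the survey [14]. For positive feedback, Krisztin, Walther and Wu [17] described the closure of a three-dimensional unstable set. Krisztin and Walther [16] proved that this closure is the global attractor for a class of odd nonlinearities with a convexity property. Krisztin [13] treated negative feedback under hypotheses of the same kind. Monotonicity alone does not suffice: the attractor studied by Krisztin and Vas [15] contains further periodic orbits, whose unstable sets lie outside these closures.

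The nonlinearity of Eq. (1.1) is not odd, and its analysis has needed other methods. A periodic solution is called *slowly oscillating* (an SOP solution) if its zeros are more than one delay apart. The following theorem is due to Wright [27] for $\alpha\le3/2$. It was extended in [2] and completed by van den Berg and Jaquette [3].

**Theorem A.** *If $0<\alpha\le\pi/2$, then every solution of Eq. (1.1) tends to $0$ as $t\to\infty$.*

Jones' conjecture was proved by Jaquette [10], building on [3, 11, 18, 28].

**Theorem B.** *If $\alpha>\pi/2$, then Eq. (1.1) has exactly one SOP solution up to time translation.*

Bánhelyi, Csendes, Krisztin and Neumaier [2] proposed the *generalized Wright conjecture*
$$\mathcal A=\overline{\mathcal W^u(0)}\qquad\text{for every }\alpha>0 .$$
(The same name is also used for a different problem, the global stability of equations with negative Schwarzian derivative.) The obstacle has been the number of rapidly oscillating periodic orbits. Jaquette showed that they all lie on the Hopf branches. He conjectured that these branches have no folds, and discussed the relation between the two conjectures [10, Sections 1 and 7]. López-Nieto [19] obtained a global parametrization of the branches for general monotone feedback, which does not decide whether folds occur.

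We prove both conjectures. After rescaling time, Eq. (1.1) becomes
$$\dot x(t)=1-e^{x(t-\tau)} \tag{1.2}$$
with $\tau=\alpha$. For $\tau>\pi/2$, let $T(\tau)$ be the minimal period of the SOP solution of Eq. (1.2). Our first result is the following.

**Theorem 1.1.** *The function $T$ is a strictly increasing homeomorphism from $(\pi/2,\infty)$ onto $(2\pi,\infty)$, and its inverse is continuously differentiable.*

The main result describes the attractor for all parameter values.

**Theorem 1.2.** *Let $\alpha>0$ and $n=n(\alpha)$.*

*(i) Eq. (1.1) has exactly $n$ periodic orbits $\mathcal O_0,\dots,\mathcal O_{n-1}$. The elements of $\mathcal O_k$ have $2k$ or $2k+1$ sign changes.*

*(ii) There is a heteroclinic orbit from $0$ to each $\mathcal O_k$. For $k\ge1$, the orbit $\mathcal O_k$ is hyperbolic and has exactly $2k$ Floquet multipliers outside the unit circle. If $n\ge1$, then $\mathcal W^u(\mathcal O_0)=\mathcal O_0$.*

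*(iii) The global attractor is*
$$\mathcal A=\mathcal W^u(0)\cup\bigcup_{k=0}^{n-1}\mathcal W^u(\mathcal O_k)=\overline{\mathcal W^u(0)}.$$

Jaquette also conjectured that $T(\tau)/\tau$ is increasing. That stronger monotonicity is neither proved nor needed here.

We use Theorems A and B, whose proofs are computer-assisted, as stated. Our own estimates require only finitely many evaluations of elementary functions. Decimal bounds are rounded in the safe direction.

Section 2 collects known results. Section 3 introduces a compact operator $K$, the linearization of Eq. (1.2) *at fixed period*. It fixes $\dot x$, and the induced operator $\bar K$ on the quotient by $\dot x$ preserves a cone defined by star-shaped planar curves. Theorem 1.1 follows if the spectral radius of $\bar K$ is less than $1$. This is true near $\tau=\pi/2$, so it suffices to show that the spectral radius never equals $1$.

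Section 4 does this in two ways. When $\max e^x\le2.4$, we use Fourier series and an exact identity that supplies the cancellation needed near the Hopf point. When $\max e^x\ge2.4$, we use the fact that $x+e^{-x}$ and $\dot x^2$ lie in the range of $I-\bar K$, and we find a combination of them in the interior of the cone. Explicit elements of the range are used in a similar spirit in nondegeneracy proofs for ground states, for example in [7]. Section 5 derives Theorem 1.2 by means of a discrete Lyapunov functional.

## 2. Preliminaries

**Semiflow and limit sets.** We refer to [9] for the basic theory. The maps $\Phi(t,\cdot)$ and their derivatives are injective, and the norms of $C$ and $C^1$ induce the same topology on $\mathcal A$.

We use the Poincaré–Bendixson theorem of Mallet-Paret and Sell [22]. Each limit set of a solution in $\mathcal A$, forward or backward, is either a periodic orbit or consists of orbits that tend to $0$ in both time directions. By Theorem 7.1 of [22], a periodic solution has exactly two critical points per minimal period.

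**A discrete Lyapunov functional.** For $\varphi\in C\setminus\{0\}$, let $V(\varphi)\in\{1,3,\dots,\infty\}$ be the number of sign changes of $\varphi$, rounded up to an odd number. Solutions in $\mathcal A$, their differences, and solutions of the variational equations along them all satisfy equations
$$\dot z(t)=-c(t)z(t-1), \tag{2.1}$$
where $c$ is continuous and lies between two positive constants. See [21] for parts (i) and (ii) of the next lemma, and [1, 4] for part (iii).

**Lemma 2.1.** *Let $z$ be a nonzero solution of Eq. (2.1).*

*(i) $V$ is lower semicontinuous, and $V(z_t)$ is nonincreasing in $t$.*

*(ii) If $V(z_{t-3})=V(z_t)<\infty$, then $V$ is constant on a $C^1$-neighborhood of $z_t$.*

*(iii) If $V(z_t)<\infty$ for some $t$, then $z$ does not decay faster than every exponential as $t\to\infty$.*

**Floquet spaces.** By an *exponent* we mean the real part of a Floquet exponent. The next lemma comes from [21] and [20, Theorem 5.1].

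**Lemma 2.2.** *Let $c$ be periodic or constant. The Floquet multipliers of Eq. (2.1), counted with multiplicity, form pairs with two-dimensional real generalized eigenspaces $\mathcal G_0,\mathcal G_1,\dots$. Each pair has positive product, and the exponents of $\mathcal G_j$ are strictly larger than those of $\mathcal G_{j+1}$.*

*Let $\mathcal E_j=\mathcal G_0\oplus\dots\oplus\mathcal G_{j-1}$, and let $\mathcal F_j$ be the complementary spectral subspace. Then $V<2j$ on $\mathcal E_j\setminus\{0\}$, and $V>2j$ on $\mathcal F_j\setminus\{0\}$.*

We need the following standard consequence.

**Proposition 2.3.** *Let $z$ be a nonzero solution of Eq. (2.1). Let $c_*>0$ be periodic or constant, with spaces $\mathcal E_j,\mathcal F_j$.*

*(i) Suppose that $c-c_*\to0$ and $e^{-\kappa t}z(t)$ is bounded as $t\to\infty$, where $\kappa$ is smaller than the exponents of $\mathcal E_j$. Then $V(z_t)>2j$ for all $t$.*

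*(ii) Suppose that $c-c_*\to0$ and $e^{-\kappa t}z(t)$ is bounded as $t\to-\infty$, where $\kappa$ is larger than the exponents of $\mathcal F_j$. Then $V(z_t)<2j$ for all $t$.*

*Proof.* Let $l\ge1$ be a period of $c_*$, and put $w_m=z_{ml}/\|z_{ml}\|$. By the roughness of exponential dichotomies, the distance of $w_m$ from $\mathcal F_j$ tends to $0$ as $m\to\infty$ in case (i). In case (ii), its distance from $\mathcal E_j$ tends to $0$ as $m\to-\infty$.

(i) Suppose that $V(z_t)<2j$ for some $t$. By Lemma 2.1(iii), the ratio $\|z_{(m-1)l}\|/\|z_{ml}\|$ is bounded along a subsequence. By the Arzelà–Ascoli theorem, $(w_m)$ has a limit point in $\mathcal F_j\setminus\{0\}$. Lemma 2.1(i) gives $V<2j$ at this point, contrary to Lemma 2.2.

(ii) The sequence $(w_m)$ has a limit point in $\mathcal E_j\setminus\{0\}$. Along the solution of the limiting equation starting there, $V$ is eventually constant and less than $2j$. By Lemma 2.1(ii), $V(z_t)<2j$ for a sequence of times tending to $-\infty$, and hence for all $t$. ∎

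## 3. The slowly oscillating branch and a positive operator

### 3.1. The branch

In Sections 3 and 4, $x$ is the SOP solution of Eq. (1.2), and
$$y=e^x,\quad u=\dot x,\quad Y=\max y,\quad \omega=\frac{2\pi}{T},\quad \theta=\omega\tau,\quad \epsilon=\frac\pi2-\theta .$$
SOP solutions and their periods are bounded for bounded $\tau>\pi/2$, and the solutions can shrink to $0$ only at $\tau=\pi/2$ [23]. By Theorem B, the period and the profile $\phi\mapsto x(\phi/\omega)$ therefore depend continuously on $\tau$, up to translation. Near $\tau=\pi/2$ they form the Hopf branch [5], along which $x\to0$, $\omega\to1$ and $\epsilon\to0$.

Write $y(t)=\sum_k y_ke^{ik\omega t}$. Integrating Eq. (1.2) over a period gives $y_0=1$. Since $y-1$ has only two sign changes per period, $y_1\ne0$. Whenever we use Fourier series, we shift time so that $y_1>0$, and we put
$$a=y_1,\qquad b=|y_2|,\qquad \Sigma_m=\sum_{k\ge m}|y_k| .$$
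As in [3, 10, 18], the equation $\dot y(t)=y(t)(1-y(t-\tau))$ becomes a quadratic system. For $k\ge1$ it reads
$$D_ky_k=\sum_{j=1}^{k-1}\cos\left((j-\tfrac k2)\theta\right)y_jy_{k-j}+2\sum_{j\ge1}\cos\left((j+\tfrac k2)\theta\right)\bar y_jy_{k+j}, \tag{3.1}$$
where
$$D_k=-ik\omega e^{ik\theta/2}-e^{-ik\theta/2},\qquad |D_k|^2=1+k^2\omega^2-2k\omega\sin k\theta .$$
For $k=0$ it reads
$$\sum_{j\ge1}|y_j|^2\cos j\theta=0. \tag{3.2}$$

As $\tau\to\pi/2$, the numbers $|D_k|$, $k\ge2$, stay bounded away from $0$. So (3.1) gives $\Sigma_m=O(a^m)$ successively for $m=2,3,4$, and then
$$\frac{y_2}{a^2}\to\frac1{2+i},\qquad \frac{y_3}{ay_2}\to\frac{1-i}4,\qquad \frac{1-\omega e^{-i\epsilon}}{a^2}\to\frac{3+i}5. \tag{3.3}$$

The next two propositions are known, and we include short proofs. Nussbaum [24] excluded the case $T=4\tau$. The proof below uses the Lyapunov function of the four-species hypercycle [25].

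**Proposition 3.1.** *$T>4\tau$ for all $\tau>\pi/2$.*

*Proof.* By (3.3), the inequality holds near $\pi/2$. It suffices to exclude $T=4\tau$. In that case the functions $v_j=y(\cdot-j\tau)$ satisfy $\dot v_j=v_j(1-v_{j+1})$, $j\in\mathbb Z/4$, and
$$\frac d{dt}\log\frac{v_0v_1v_2v_3}{(v_0+v_1+v_2+v_3)^4}=-\frac{(v_0-v_1+v_2-v_3)^2}{v_0+v_1+v_2+v_3}.$$
Periodicity forces $v_0-v_1+v_2-v_3\equiv0$. Differentiating gives $(v_0-v_2)(v_1-v_3)\equiv0$. Near a maximum point of $y$ we have $v_0>v_2$, so $v_1=v_3$ there. Differentiating this equality gives $v_2=v_0$, a contradiction. ∎

The second proposition is a case of the nesting property in [19]. We prove it by a phase-plane comparison in the manner of Kaplan and Yorke [12].

**Proposition 3.2.** *If $\tau_1<\tau_2$, then the closed curve $(x,u)$ for $\tau_1$ lies in the interior of the curve for $\tau_2$. In particular, $Y$ increases strictly with $\tau$.*

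*Proof.* Fix $\tau_2$. The assertion holds for $\tau_1$ near $\pi/2$. If it fails somewhere, then for some $\tau_1<\tau_2$ the first curve touches the second from inside. Denote the two solutions by $x^1,x^2$ and their maxima by $M_1\le M_2$. Then $x^2$ passes each level at least as fast as $x^1$ does in the same direction. Shift time so that the contact occurs at $t=0$:
$$x^1(0)=x^2(0)=\eta,\qquad x^1(-\tau_1)=x^2(-\tau_2)=\eta' .$$

If $x^2$ is monotone on $[-\tau_2,0]$, it takes time $\tau_2$ to move from $\eta'$ to $\eta$, while the slower $x^1$ takes at most $\tau_1$. This is impossible. In particular, the curves cannot touch at an extremum, so $M_1<M_2$, and the minima differ too.

Otherwise $x^2$ has exactly one extremum in $(-\tau_2,0)$, say a maximum. Then $\eta'>0$, and $M_2-\eta$ is the integral of $e^{x^2}-1$ over the ascent of $x^2$ from $0$ to $\eta'$. The corresponding integral for $x^1$ is no smaller, and it is at most $M_1-\eta$. Hence $M_1\ge M_2$, a contradiction. A minimum is treated in the same way. ∎

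### 3.2. The operator

For a $T$-periodic function $z$, define the weighted mean
$$\langle z\rangle=\frac1T\int_0^Tyz\,dt .$$
Then $\langle1\rangle=1$ and $\langle u\rangle=0$. Let $\mathcal X$ be the space of $T$-periodic $C^1$-functions modulo constants. Define the compact operator $K:\mathcal X\to\mathcal X$ by
$$\frac d{dt}(Kz)(t)=-y(t-\tau)\big(z(t-\tau)-\langle z\rangle\big).$$
Eq. (1.2) and its first two derivatives give
$$K(1-1/y)=x,\qquad Ku=u,\qquad K(\dot u+u^2)=\dot u. \tag{3.4}$$

Let $\bar K$ be the induced operator on $\bar{\mathcal X}=\mathcal X/\mathbb Ru$, and let $\varrho(\tau)$ be its spectral radius. In the variable $\phi=\omega t$, the operator $K$ is norm-continuous in $\tau$. The eigenvalues of $\bar K$ are those of $K$ with one copy of $1$ removed. Hence $\varrho$ is continuous.

The function
$$[z]=u\dot z-\dot u\,(z-\langle z\rangle)$$
depends only on the class of $z$ in $\bar{\mathcal X}$. Put $\mathcal S=\{z\in\bar{\mathcal X}:[z]\ge0\}$.

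**Proposition 3.3.** *There is a continuous linear functional $\nu$ on $\bar{\mathcal X}$ such that $\nu\bar K=\varrho\nu$, $\nu\ge0$ on $\mathcal S$, and $\nu(z)>0$ whenever $[z]>0$ everywhere.*

*Proof.* The set $\mathcal S$ is a closed convex cone. As the zeros of $u$ are simple, $[z]\equiv0$ only for the zero class.

The function $u$ has two critical points per period, both nondegenerate. So $u=A_0+A_1\cos\vartheta(t)$ with $A_1>0$ and $\dot\vartheta>0$. For $z=\sin\vartheta$, the curve $(u,z)$ is a positively oriented ellipse. It surrounds its barycenter $(0,\langle z\rangle)$, so $[z]>0$. Thus classes with $[z]>0$ exist. They are interior points of $\mathcal S$ and are dense in $\mathcal S$.

Let $[z]>0$ and $\langle z\rangle=0$. The vector $(u,z)$ turns strictly counterclockwise. It makes one turn per period, because $u$ has two zeros. The tangent vector of the closed curve $(u,Kz)$ is
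$$-y(t-\tau)\,\big(u(t-\tau),z(t-\tau)\big).$$
Hence this curve is strictly convex and positively oriented. It surrounds its barycenter, so $[Kz]>0$.

It follows that $\bar K\mathcal S\subset\mathcal S$ and $\varrho>0$. The Krein–Rutman theorem gives a nonzero eigenfunctional $\nu$ for $\varrho$ that is nonnegative on $\mathcal S$. It is then positive at interior points. ∎

**Proposition 3.4.** *Suppose that $1$ is not an eigenvalue of $\bar K$ at $\tau=\tau_0$. Then $T$ is injective near $\tau_0$, and the delay and the suitably translated profile are $C^1$-functions of $T$ there. The function $z=T\,\partial x/\partial T$, taken at fixed $\phi$, satisfies $\langle z\rangle=0$ and*
$$(I-K)z=x+\Big(\tau-T\frac{d\tau}{dT}\Big)u\quad\text{in }\mathcal X. \tag{3.5}$$

*Proof.* Modulo constants, the profile solves
$$x(\phi)=\frac T{2\pi}\int^{\phi-\theta}\Big(1-e^x\big/\overline{e^x}\Big),$$
where the bar denotes the ordinary mean. This equation is of class $C^1$ in $(x,\theta,T)$. Its linearization in $(x,\theta)$ is
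$$(z,\vartheta)\mapsto(I-K)z+\vartheta u/\omega .$$
Since $I-\bar K$ is invertible, this map is onto, and its kernel is $\mathbb Ru\times\{0\}$. After the translation is fixed, the implicit function theorem gives a locally unique solution $(x,\theta)$, of class $C^1$ in $T$. Differentiation gives (3.5). The normalization $\overline{e^x}=1$ gives $\langle z\rangle=0$. ∎

## 4. The proof of Theorem 1.1

We show that $\varrho\ne1$, first for $Y\le2.4$ and then for $Y\ge2.4$. In each range we begin with estimates on the solution.

### 4.1. Fourier coefficients for $Y\le2.4$

**Proposition 4.1.** *If $Y\le2.4$, then*
$$0.77\le\omega\le1,\quad 0\le\epsilon\le0.12,\quad a\le0.6,\quad a+b\le0.723,\quad 0.37a^2\le b\le0.625a^2, \tag{4.1}$$
$$|y_3|\le0.52ab,\quad |y_4|\le0.152ab,\quad |y_5|\le0.12ab,\quad \Sigma_6\le0.105ab. \tag{4.2}$$

*Proof.* By Proposition 3.2, the delays with $Y\le2.4$ form an interval starting at $\pi/2$. By (3.3), all the inequalities are strict near $\pi/2$. So it suffices to assume (4.1), (4.2) and $Y\le2.4$, and to deduce that (4.1) and (4.2) are strict.

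These assumptions give
$$b\le0.1826,\qquad b/a\le0.338,\qquad ab\le0.0987,\qquad \Sigma_1\le0.812. \tag{4.3}$$
The numbers $c_m=2|\cos(m\theta/2)|$ satisfy
$$\sqrt2\le c_1\le1.497,\quad c_2\le0.24,\quad 1.138\le c_3\le1.415,\quad c_5\le1.77,\quad c_6\le0.705,\quad c_7\le1.415 .$$
The formula for $|D_k|^2$ gives
$$1.624\le|D_2|\le2.237,\qquad 3.264\le|D_3|\le4,\qquad |D_4|\ge3.238,$$
$$|D_5|\ge2.85,\qquad |D_6|\ge4.03,\qquad |D_k|\ge5.9\ \ (k\ge7),\qquad |D_k|\ge0.65k\ \ (k\ge6).$$
Moreover,
$$D_2=2\omega e^{-i\epsilon}+ie^{i\epsilon},\qquad D_3=e^{i\pi/4}\big(3\omega e^{-3i\epsilon/2}+e^{3i\epsilon/2}\big),\qquad D_4=4i\omega e^{-2i\epsilon}+e^{2i\epsilon},$$
so that
$$21.9^\circ\le\arg D_2\le33^\circ,\qquad 39.7^\circ\le\arg D_3\le45^\circ,\qquad 0<\arg D_4\le76^\circ .$$

*1. The modes $k\ge6$.* Take moduli in (3.1) and sum over $k\ge6$:
$$\sum_{k\ge6}|D_k||y_k|\le c_2b|y_4|+(|y_3|+|y_4|)^2+2\Sigma_1|y_5|+2\Sigma_1|y_6|+4\Sigma_1\Sigma_7 .$$
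The first three terms on the right add up to at most $0.247ab$. Moving the last two to the left gives $2.4\Sigma_6\le0.247ab$, so $\Sigma_6<0.105ab$. The whole right side is at most $0.589ab$. Hence
$$\sum_{k\ge4}k|y_k|\le(0.608+0.6+0.907)ab\le0.209. \tag{4.4}$$

*2. The modes $5$, $4$ and $3$.* We have
$$2.85|y_5|\le c_3a|y_4|+c_1b|y_3|+1.415a\Sigma_6\le(0.364a+0.779b)ab\le0.339ab,$$
so $|y_5|<0.12ab$. Next, $D_4y_4=y_2^2+E_4$ with
$$|E_4|\le c_2a|y_3|+c_6a|y_5|+2b\Sigma_6\le0.21(a+b)ab\le0.152ab .$$
Thus $|y_4|\le(0.338+0.152)ab/3.238<0.152ab$.

Put $\gamma=y_3/(ay_2)$. Then $D_3\gamma=c_1+E_3$ with
$$|E_3|\le1.77\cdot0.152a+1.415\cdot0.12b+1.04\cdot0.105ab\le0.194 .$$
Therefore
$$0.305\le|\gamma|<0.52,\qquad -53^\circ\le\arg\gamma\le-31^\circ,\qquad \operatorname{Re}\gamma\ge\frac{1-0.194}4=0.2015. \tag{4.5}$$

*3. The mode $2$.* Here (3.1) reads $(D_2+2a^2\gamma\cos2\epsilon+E_2)\,y_2=a^2$, where
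$$|E_2|\le(0.705\cdot0.152+1.04\cdot0.12a+0.304\cdot0.105a)\,ab\le0.02 .$$
The middle term has modulus at most $0.375$, and its angle with $D_2$ is at most $86^\circ$. So the factor multiplying $y_2$ has modulus between $1.604$ and $2.632$. This gives $0.37a^2<b<0.625a^2$. Together with $a+b\le0.723$, it gives $a<0.6$. Taking arguments, we obtain
$$y_2=be^{-i\delta},\qquad 7.8^\circ\le\delta\le33.8^\circ. \tag{4.6}$$

*4. The sum $a+b$.* Evaluate $y$ at $\omega t=\delta/3$. The real parts of the first two modes add up to $(a+b)\cos(\delta/3)$. The third mode equals $\gamma ab$. The fourth has real part at least $-(0.15b^2+0.152ab)/3.238\ge-0.063ab$. Hence
$$2.4\ge Y\ge1+1.961(a+b)+2(0.2015-0.063-0.225)ab,$$
which gives $a+b<0.723$.

*5. The parameters $\epsilon$ and $\omega$.* By (3.2), $\sin\epsilon=(b/a)^2(\cos2\epsilon+E_0)$ with $-0.018\le E_0\le0.053$. This excludes $\epsilon=0$ and $\epsilon=0.12$, and it shows that
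$$0.95(b/a)^2\le\sin\epsilon\le1.06(b/a)^2 .$$
For $k=1$, Eq. (3.1) reads
$$1-\omega e^{-i\epsilon}=c_3e^{i\theta/2}y_2+E_1,\qquad |E_1|\le(0.9204b+0.181ab)\,b\le0.186b .$$
Its real part gives $1-\omega\cos\epsilon\ge(1.138\cos38^\circ-0.186)b>0.7b$. As $1-\cos\epsilon\le0.12\sin\epsilon<0.1b$, we get $\omega<1$.

Finally, suppose that $\omega=0.77$. By the Cauchy–Schwarz inequality,
$$|1-\omega e^{-i\epsilon}|\ge(0.23^2+0.77\sin^2\epsilon)^{1/2}\ge0.212+0.339\sin\epsilon .$$
On the other hand, $c_3=2\cos(\pi/4+3\epsilon/2)\le1.431-2.43\epsilon$. Hence
$$0.212\le1.617b-(0.339+2.43b)\sin\epsilon\le1.617b-0.95(0.339+2.43b)\frac{b^2}{(0.723-b)^2}.$$
The last expression is concave in $b\in[0,0.1826]$. At the right endpoint its derivative exceeds $0.1$, and its value is below $0.211$. This is a contradiction. ∎

### 4.2. The eigenvalue $1$ for $Y\le2.4$

**Proposition 4.2.** *If $Y\le2.4$, then $1$ is not an eigenvalue of $\bar K$.*

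*Proof.* Suppose that it is. Then some nonzero real functional on $\bar{\mathcal X}$ is invariant under $\bar K$. Write it as $w\mapsto\int_0^Ty\psi w\,dt$ with a periodic distribution $\psi$. As $K$ maps $-\dot w(\cdot+\tau)/y$ to $w$, we have
$$\int_0^Ty\psi w\,dt=-\int_0^T\psi(t)\dot w(t+\tau)\,dt\quad\text{for smooth periodic }w,\qquad \int_0^T\psi\dot y\,dt=0. \tag{4.7}$$
Thus $\dot\psi(t-\tau)=y(t)\psi(t)$, and $\psi$ is smooth. Its Fourier coefficients satisfy
$$(ik\omega e^{-ik\theta}-1)\psi_k=\sum_{j\ne k}y_{k-j}\psi_j. \tag{4.8}$$
The factor on the left has modulus $|D_k|$. Normalize $\psi$ so that
$$\max\Big\{|\psi_1|,\ \frac{|\psi_2|}{0.88a},\ \frac{|\psi_3|}{0.38a},\ \max_{k\ge4}\frac{|\psi_k|}{0.23a}\Big\}=1 .$$
We show that all four quantities are less than $1$.

*1. The modes $k\ge2$.* Eq. (4.8) for $k=0$ gives $|\psi_0+2a\operatorname{Re}\psi_1|\le0.38a$. For $k=2$, the main part of the terms with $|j|\le1$ is
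$$a\psi_1-2ay_2\operatorname{Re}\psi_1+y_3\bar\psi_1=a\big((1-y_2)\psi_1-(1-\gamma)y_2\bar\psi_1\big).$$
By (4.5) and (4.6), its modulus is at most $a(|1-y_2|+b)\le1.037a$. The terms with $j\ge3$ contribute at most $a\big(0.38a+0.23(\Sigma_1-a)\big)$.

We estimate all other terms in (4.8) by their moduli, using (4.2) and (4.3). After division by $a$, the contributions are bounded as follows.

| $k$ | $j\le-2$ | $j=-1,0,1$ | $j\ge2$ | total | lower bound for $\lvert D_k\rvert$ times the weight of $\psi_k$ |
|---|---|---|---|---|---|
| $2$ | $0.033$ | $1.107$ | $0.277$ | $1.417$ | $1.624\cdot0.88>1.429$ |
| $3$ | $0.020$ | $0.489$ | $0.528+0.187$ | $1.224$ | $3.264\cdot0.38>1.240$ |
| $4$ | $0.010$ | $0.153$ | $0.161+0.228+0.187$ | $0.739$ | $3.238\cdot0.23>0.744$ |
| $\ge5$ | $0.010$ | $0.076$ | $0.046+0.070+0.374$ | $0.576$ | $2.85\cdot0.23>0.655$ |

So the last three quantities in the normalization are less than $1$.

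*2. Two identities.* The second equation in (4.7) says that
$$\sum_{k\ge1}\operatorname{Re}\big(\bar\psi_k\,iky_k\big)=0. \tag{4.9}$$
With (4.4), this gives
$$|\operatorname{Im}\psi_1|\le2\cdot0.88b+3\cdot0.38|y_3|+0.23\cdot0.209<0.43 .$$

Let $\Lambda$ be the Fourier multiplier $|k|$. The choice $w=\Lambda x$ in (4.7) gives $\int_0^T\psi\,(y\Lambda x-\Lambda y)\,dt=0$. The Fourier coefficients $\hat x_j$ of $x$ satisfy
$$ky_k=\sum_jj\hat x_jy_{k-j},\qquad j\omega\hat x_j=ie^{-ij\theta}y_j\quad(j\ne0).$$
Hence, for $k\ge0$, the $k$th coefficient of $y\Lambda x-\Lambda y$ is $2H_k/\omega$, where
$$H_k=-i\sum_{j\ge1}e^{ij\theta}\bar y_jy_{k+j}.$$
By (3.2), $H_0$ is real, and
$$H_0\ge a^2\cos\epsilon-\sum_{k\ge3}|y_k|^2\ge0.982a^2 .$$
Eliminating $\psi_0$ by means of (4.8) for $k=0$, we obtain
$$\sum_{k\ge1}\operatorname{Re}\big(\bar\psi_k\,(y_k-H_k/H_0)\big)=0. \tag{4.10}$$

*3. The real part of $\psi_1$.* By (4.2) and (4.3),
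$$H_1=e^{-i\epsilon}ay_2(1+E),\quad |E|\le0.115,\qquad H_2=a^2y_2(e^{-i\epsilon}\gamma+E'),\quad |E'|\le0.073 .$$
Write $H_1/H_0=a(p-iq)$. Then $p^2+q^2\le0.71^2$, and $q>0$ by (4.6). In particular,
$$1-p\ge0.29+0.7q^2 .$$

Put $\gamma'=H_2/(H_0y_2)$. By (4.5), $\operatorname{Im}\gamma'\le0$. The number $e^{-i\epsilon}\gamma/0.982$ has modulus in $[0.31,0.53]$ and argument in $[-60^\circ,0]$, so its distance from $1$ is below $0.89$. The disc $|1-\cdot|\le1$ is convex and contains $0$. It follows that $|1-\gamma'|\le1$.

Subtract $q$ times (4.9) from (4.10). The result is $\sum_{k\ge1}\operatorname{Re}(\bar\psi_kf_k)=0$, where
$$f_k=(1-ikq)y_k-H_k/H_0,\qquad f_1=a(1-p).$$
The remaining coefficients satisfy
$$|f_2|=b\,|1-\gamma'-2iq|\le0.1826(1+2q^2),$$
$$|f_3|\le|y_3|(1+4.5q^2)+(a|y_4|+b\Sigma_5)/H_0\le0.094+0.232q^2,$$
$$\sum_{k\ge4}|f_k|\le\Sigma_4+0.209q+\Sigma_1\Sigma_5/H_0\le0.101+0.209q\le0.122+0.523q^2 .$$
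Therefore $(1-p)|\operatorname{Re}\psi_1|\le0.225+0.53q^2$, and $|\operatorname{Re}\psi_1|<0.78$. Thus $|\psi_1|^2<0.78^2+0.43^2<1$, which contradicts the normalization. ∎

### 4.3. The shape of the solution for $Y\ge2.4$

In Subsections 4.3 and 4.4 we assume that $Y\ge2.4$, and we write
$$Y=2.4\lambda,\qquad \lambda=1+d,\qquad M=\log Y,\qquad h(v)=v-1-\log v .$$
Shift time so that $x>0$ on $(0,t_1)$ and $x<0$ on $(t_1,T)$. Then $x$ has its maximum at $\tau$ and its minimum at $t_1+\tau$. Put
$$s(t)=y(t-\tau),\qquad r(t)=y(t-2\tau),\qquad \zeta=1-1/y .$$
Then
$$u=1-s,\qquad \dot u=s(r-1),\qquad \frac d{dt}h(s)=-u(1-r).$$

Let $G(\sigma)=Y\sigma e^{1-\sigma}$. We have two basic inequalities:
$$y\le G(s),\qquad y(\tau+t)\ge G(e^t)\quad(t\in\mathbb R). \tag{4.11}$$
For the first, note that $x+h(s)$ has derivative $ur$, so its maximum is the value $M$ at $t=\tau$. For the second, integrate Eq. (1.2) from $\tau$ to $\tau+t$. Since $u<1$, we have $y(v)\le e^v$ for $v\ge0$ and $y(v)\ge e^v$ for $v\le0$.

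Let $\sigma_1<1$ solve $G(\sigma_1)=1$. It decreases with $Y$, and $\sigma_1=0.18430\ldots$ for $Y=2.4$. By (4.11), $\tau\ge-\log\sigma_1>1.69$. A further integration gives, for $\sigma\ge1$,
$$-x(2\tau+\log\sigma)\ge X(\sigma):=\int_{\sigma_1}^\sigma\frac{G(v)-1}v\,dv-M=g+Y\xi-\log\sigma, \tag{4.12}$$
where
$$\xi=1-e^{1-\sigma},\qquad g=1/\sigma_1+\log\sigma_1-Y-M .$$
For $Y=2.4$ we have $g=0.4591\ldots$. Also, $dg/dY=e^{1-\sigma_1}-1-1/Y>0.84$. Hence
$$g\ge0.459+2d,\qquad X(\sigma)\ge X_0(\sigma)+(2+2.4\xi)d,\qquad X_0(\sigma):=0.459+2.4\xi-\log\sigma .$$
The function $X$ increases as long as $G(\sigma)\ge1$. The function $X_0$ is increasing and concave in $\log\sigma$ for $1\le\sigma\le2$. We need the values
$$X_0(1.6)>1.0718,\qquad e^{X_0(1.73)}>3.17,\qquad e^{X_0(2)}>3.607,\qquad e^{X_0(2.9)}>4.2 .$$

As $x(2\tau)\le-g<0$, we have $t_1<2\tau$. Proposition 3.1 then gives $t_1+2\tau<T$. So $x<0$ at both zeros $2\tau$ and $t_1+2\tau$ of $\dot u$. Moreover, $\dot u>0$ between these zeros, and $\dot u<0$ on the rest of the period.

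Since $u\ge1-Y$, we also have
$$2\tau-t\ge\frac{x(t)+g}{Y-1}\ge\min\Big\{\frac{x(t)+0.459}{1.4},\ \frac56\Big\}\qquad(\tau\le t\le t_1). \tag{4.13}$$

**Proposition 4.3.** *We have $s(0)<0.3$ and $s(t_1)>2$. On $[0,\tau]$,*
$$1-r\ge0.368+0.77\min\{\zeta,0.375\}, \tag{4.14}$$
*and $1-r\ge0.7$ on $[\log2,\tau]$.*

*Proof.* Put $\chi(t)=1-\exp\big(-X_0(\min\{e^t,2\})\big)$ and $c=1-s(0)>0$. For $t\in[0,\tau]$, the number $r(t)$ is a value of $y$ on $[2\tau+t,T-\tau]$. On $[2\tau,T]$ the function $y$ first decreases and then increases. Hence (4.12) gives
$$1-r\ge\min\{\chi,c\}\quad\text{on }[0,\tau].$$
The function $\chi$ is concave, $\chi(0)>0.368$ and $\chi(\log2)>0.7$. So $\int_0^\tau(0.7-\chi)_+\,dt<0.116$.

Suppose that $c\le0.7$. As $0\le u\le c$ on $[0,\tau]$,
$$h(1-c)=\int_0^\tau u(1-r)\,dt\ge c\,(M-0.116).$$
But $h(1-c)/c\le h(0.3)/0.7<0.72$, while $M>0.875$. Therefore $c>0.7$. This proves the assertions on $s(0)$ and on $[\log2,\tau]$.

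For $1\le\sigma\le1.6$, concavity gives $X_0(\sigma)\ge0.459+1.3\log\sigma$. Since $e^t\ge y(t)$, we get $1-\chi\le0.632(1-\zeta)^{1.3}$ when $\zeta\le0.375$. This convex function of $\zeta$ lies below its chord on $[0,0.375]$. As $\chi$ is nondecreasing, (4.14) follows.

Finally, let $y(t_2)=2$ with $0<t_2<\tau$. Then
$$h(s(t_2))=\int_{t_2}^\tau u(1-r)\,dt\ge0.7\log1.2>h(0.6),$$
so $u>0.4$ on $[0,t_2]$. Hence
$$x(\tau+t_2)=M-\int_0^{t_2}(y-1)\,dt\ge M-h(2)/0.4>0 .$$
Thus $t_2<t_1-\tau<\tau$, which gives $s(t_1)>2$. ∎

### 4.4. An interior point of the cone for $Y\ge2.4$

Define
$$N=h(1/y)=x+e^{-x}-1,\qquad N_0=h(1/Y).$$
Where $\dot u\ne0$, put
$$B=\frac{1/y-1}{\dot u},\qquad P=N+Bu^2 .$$
Then $\dot N=-Bu\dot u$. If $L(v)=c+mv$ and $F=N+mu^2$, it follows that
$$u\dot F-\dot u\,(F-c)=\dot u\,\big(L(u^2)-P\big). \tag{4.15}$$
We want the right side to be negative and $c=\langle F\rangle$. We do not know $\langle F\rangle$ accurately, so we find two lines with the correct sign and interpolate between them. These lines are
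$$L_1(v)=N_0+1.43\lambda^2v,\qquad L_2(v)=\lambda^3+0.39v .$$

**Proposition 4.4.** *Where $\dot u<0$, we have $P\le L_1(u^2)$ and $P<L_2(u^2)$. Where $\dot u>0$, we have $P\ge L_1(u^2)$ and $P>L_2(u^2)$.*

*Proof.* Evaluation at $\lambda=1$ and differentiation give
$$N_0\le0.293\lambda^2,\qquad 1-1/Y\le0.584\lambda^{3/4},\qquad (1-\sigma_1)^2\le0.666+0.37d .$$
We also use $e^d\ge\lambda$, and $h(cv)\ge c\,h(v)$ for $c,v\ge1$. We divide the period into five parts.

*1. The interval $0\le t\le\tau$.* The inequality $1+1.5s\le1.075e^s$ and (4.11) give
$$1/s\le7.014\lambda(1-\zeta)-1.5 .$$
Denote the right side of (4.14) by $R(\zeta)$. For $0\le\zeta\le1$,
$$\zeta(5.514-7.014\zeta)\le1.71R(\zeta),\qquad 7.014\,\zeta(1-\zeta)\le2.7R(\zeta).$$
For $\zeta\le0.375$, these are quadratic inequalities with negative discriminants. For larger $\zeta$, it suffices to maximize the left sides. Therefore
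$$B=\frac{\zeta}{s(1-r)}\le1.71+2.7d\le1.43\lambda^2+0.28 .$$

As a function of $y\in[1,Y]$, the difference $N_0-N-\frac12(1-y/Y)$ first increases and then decreases. It is nonnegative at both ends. With (4.11), this gives
$$N_0-N\ge\tfrac12\big(1-(1-u)e^u\big)\ge\big(\tfrac14+\tfrac u6\big)u^2 .$$
So $P\le L_1(u^2)$ if $u\ge0.2$. If $u\le0.2$, the same conclusion follows from
$$B\le\frac{0.584\lambda}{0.8\cdot0.656}<1.43\lambda^2 .$$
Finally, $u\le1-\sigma_1$ by (4.11). Hence
$$L_1(u^2)-0.39u^2\le0.99+2.9d+2.4d^2+0.6d^3<\lambda^3 .$$

*2. The interval $\tau\le t\le t_1$.* Proposition 4.3 and $\tau>1.69$ give $u\ge0.7$ on $[-5/6,0]$. By (4.13),
$$-\log r\ge\min\{(x+0.459)/2,\ 0.583\}.$$
If $x\le0.707$, then $-\log r\ge0.82x$, so $\zeta/(1-r)\le1/0.82$. Otherwise $1-r\ge0.441$. In both cases,
$$\zeta/(1-r)\le1.33\lambda^{3/4}.$$
As $s\ge1$, this gives $B<1.43\lambda^2$ and $P\le L_1(u^2)$. Moreover, $u^2/s\le0.584\lambda^{3/4}|u|$, so
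$$P\le N_0+0.78\lambda^{3/2}|u|\le N_0+0.39\lambda^3+0.39u^2<L_2(u^2).$$

*3. The intervals $t_1\le t<2\tau$ and $t_1+2\tau<t\le T$.* It suffices to prove $|\dot u|\le u^2$, because then $P\le N-(1/y-1)=x\le0$. On the second interval, this follows from $s\le s(0)<0.3$.

On the first interval, we use that $u$ decreases on $[0,\tau]$:
$$M\le M-x=\int_0^{t-\tau}(y(v)-1)\,dv\le\frac{h(s)}{1-r}\le\frac{u^2}{(s+1)(1-r)} .$$
Since $s/(s+1)\le Y/(Y+1)<M$, we obtain $|\dot u|=s(1-r)\le u^2$.

*4. The interval $2\tau<t\le t_1+\tau$.* Here $s$ decreases from $Y$ to $1$. Define $\sigma>1$ by $s=G(\sigma)$. The two inequalities in (4.11) give $r\le\sigma\le e^{t-2\tau}$. As $x$ decreases, (4.12) yields
$$1/y\ge e^{X(\sigma)},\qquad \dot u\le Y\sigma(\sigma-1)e^{1-\sigma}\le1.18Y\xi. \tag{4.16}$$
The last step uses $v(1+v)\le1.18(e^v-1)$ for $v\ge0$.

Let $\sigma\le2$. Then $\log\sigma\le1.1\xi$ and $u^2\ge0.586$. With $v=0.459+(Y-1.1)\xi$, we have $1/y\ge\lambda^2e^v$. The elementary inequality $e^v-1\ge3.12(v-0.459)$ gives
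$$B\ge\frac{3.12\,(Y-1.1)}{1.18\,Y}\lambda^2\ge1.43\lambda^2 .$$
If $v\ge0.7$, then $N\ge0.31\lambda^2\ge N_0$. If $v\le0.7$, then $3.12$ can be replaced by $4$. In that case $B\ge1.83\lambda^2$, and
$$P-1.43\lambda^2u^2\ge(0.123+0.4\cdot0.586)\lambda^2\ge N_0 .$$
Thus $P\ge L_1(u^2)$.

The bound on $B$ also shows that $N+0.715\lambda^2u^2$ is nondecreasing while $\sigma\le2$. Since $|u(2\tau)|=Y-1\ge1.4\lambda$, we obtain
$$P\ge1.4\lambda^4+0.715\lambda^2u^2>L_2(u^2).$$

Now let $\sigma\ge2$. Then $u^2\le0.587(1+2.31d)^2$, and
$$P\ge h(3.607e^{3.5d})\ge1.32+9d+22d^2+25d^3+22d^4 .$$
This exceeds both
$$L_1(u^2)\le1.14+7d+14d^2+13d^3+5d^4\qquad\text{and}\qquad L_2(u^2)\le1.23+5d+5d^2+d^3 .$$

*5. The interval $t_1+\tau\le t<t_1+2\tau$.* Put $W=1/\min y$. By (4.12), $W\ge e^{X(2.9)}\ge4.2e^{4d}$. We claim that
$$B\ge2.28\lambda^3. \tag{4.17}$$
Since $s(t_1)>2$, the interval consists of an initial part where $r\ge2$ and a final part where $r<2$.

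On the initial part, $x-h(s)$ has derivative $u(2-r)\le0$. Hence $1/y\ge Wse^{1-s}$. As $1/W\le s\le1$,
$$B\ge\frac{W(2-s)-1/s}{Y-1}\ge\frac{W-1}{Y-1}\ge\frac{4.2e^{4d}-1}{1.4+2.4d}\ge2.28\lambda^3 .$$

On the final part, apply (4.16) at time $t-\tau$. As $G(1.73)>2>r$, we get
$$s\le e^{-X(1.73)}\le0.316\lambda^{-3}.$$
The function $u$ first increases and then decreases on $[t,T]$, and $u(T)>0.7$. So $u\ge0.684$ on $[t,T]$. Proposition 3.1 and (4.13), applied at time $t-2\tau$, give
$$T-t\ge4\tau-t\ge(\log r+0.459)/1.4 .$$
Hence $1/y\ge\exp\big(0.4885(\log r+0.459)\big)$. The right side is concave in $r\in[1,2]$. It exceeds $1$ at $r=1$, and it exceeds $1.755$ at $r=2$. Thus $1/y-1\ge0.755(r-1)$ and $B\ge0.755/s$. This proves (4.17).

By (4.17), the function $N+1.14\lambda^3u^2$ is nonincreasing. At the right endpoint, $u^2=(1-1/W)^2>0.58$. Hence
$$P\ge\lambda^3(0.66+1.14u^2).$$
As $u^2\le1$, this gives $P\ge L_1(u^2)$. It also gives $P>L_2(u^2)$ if $s\le0.316$.

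If $s>0.316$, then $t$ lies in the initial part, so $1/y\ge4.2\lambda^3se^{1-s}$. For $s\le0.5$, we get $N\ge0.66\lambda^3$ and $(B-0.39)u^2\ge0.47\lambda^3$. For $s\ge0.5$, we get $N\ge1.2\lambda^3$. In both cases $P>L_2(u^2)$. ∎

**Proposition 4.5.** *If $Y\ge2.4$, then $\varrho\ne1$.*

*Proof.* We first show that
$$L_1(-\langle u^2\rangle)<\langle N\rangle<L_2(-\langle u^2\rangle). \tag{4.18}$$
By (4.15) and Proposition 4.4, the quotient $(N+1.43\lambda^2u^2-N_0)/u$ is nonincreasing between consecutive zeros of $u$. It tends to $0$ as $t\to\tau$. So its numerator is nonnegative everywhere. The numerator is positive at the minimum of $x$. This proves the first inequality.

For the second, integration by parts gives
$$\langle u^2\rangle=-\langle\dot u\rangle\le\langle s\rangle=1 .$$
Since $s\le Y$,
$$\frac{h(s)}{u^2}=\int_0^1\frac{v\,dv}{1+v(s-1)}\ge\frac1\lambda\int_0^1\frac{v\,dv}{1+1.4v}>\frac{0.267}\lambda .$$
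By (4.11), $\langle N\rangle=\langle x\rangle\le M-\langle h(s)\rangle$. Therefore
$$\langle N\rangle+0.39\langle u^2\rangle\le M+0.39-0.267/\lambda\le0.999+1.27d<\lambda^3,$$
and (4.18) is proved.

By (4.18), some strict convex combination $L(v)=c+mv$ of $L_1$ and $L_2$ satisfies $L(-\langle u^2\rangle)=\langle N\rangle$. This means that $F=N+mu^2$ has $\langle F\rangle=c$. By (4.15) and Proposition 4.4, $[F]<0$ wherever $\dot u\ne0$. At the two zeros of $\dot u$, we have $[F]=(1-1/y)u^2<0$. Hence $\nu(F)<0$ for the functional $\nu$ of Proposition 3.3.

On the other hand, (3.4) gives
$$N=(K-I)(1-1/y),\qquad u^2=(I-K)(\dot u+u^2).$$
If $\varrho$ were $1$, then $\nu(F)$ would be $0$. ∎

### 4.5. Monotonicity of the period

**Proposition 4.6.** *$\varrho(\tau)<1$ for all $\tau>\pi/2$.*

*Proof.* By Proposition 3.3, $\varrho$ is an eigenvalue of $\bar K$. So Propositions 4.2 and 4.5 show that $\varrho$ never equals $1$. By continuity, it suffices to consider $\tau$ near $\pi/2$.

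There $T$ is locally injective by Propositions 3.4 and 4.2, and hence strictly monotone. It is increasing, because $T>4\tau>2\pi$ and $T\to2\pi$ as $\tau\to\pi/2$.

Let $z$ be as in Proposition 3.4, and let primes denote derivatives in $\phi$. By Proposition 3.2, the quantity $x'^2/2=(Tu)^2/(8\pi^2)$ increases with $T$ at each fixed level of $x$, on both monotone arcs. Its derivative with respect to $\log T$ is $x'z'-x''z$. Hence $z\in\mathcal S$.

As $\tau\to\pi/2$, a translate of the profile $x/a$ tends to $2\cos\phi$ in $C^2$. So $[x]>0$ for $\tau$ near $\pi/2$. Applying $\nu$ to (3.5) gives
$$(1-\varrho)\,\nu(z)=\nu(x)>0 .$$
As $\nu(z)\ge0$, it follows that $\varrho<1$. ∎

*Proof of Theorem 1.1.* By Propositions 3.4 and 4.6, the continuous function $T$ is everywhere locally injective, with a $C^1$ local inverse. So it is strictly monotone. The inequality $T>4\tau$ and the limit $T\to2\pi$ as $\tau\to\pi/2$ complete the proof. ∎

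## 5. The proof of Theorem 1.2

### 5.1. The periodic orbits

*Proof of Theorem 1.2(i).* We first recall the reduction to SOP solutions; see also [10, Theorem 1.2]. Let $x$ be a periodic solution of Eq. (1.2) with delay $\alpha$ and minimal period $T$. It has two critical points per period, and hence two zeros per period. We may assume that $x>0$ on $(0,t_1)$ and $x<0$ on $(t_1,T)$.

Write $\alpha=\tau+kT$ with an integer $k\ge0$ and $0\le\tau<T$. Then $x$ has its maximum at $\tau$ and its minimum at $t_1+\tau$. So $0<\tau<\min\{t_1,T-t_1\}$, and $x$ is an SOP solution for the delay $\tau$. By Theorem A, $\tau>\pi/2$. Conversely, the SOP solution for the delay $\tau$ also solves the equation with delay $\tau+kT(\tau)$.

By Theorem B, the periodic orbits therefore correspond bijectively to the pairs $(\tau,k)$ with
$$\tau+kT(\tau)=\alpha .$$
By Theorem 1.1, the left side increases strictly from $\alpha_k$ to $\infty$. So there is exactly one orbit $\mathcal O_k$ for each $k<n$, and there is none for $k\ge n$. On any interval of length $\tau+kT$, both $x$ and $\dot x$ have $2k$ or $2k+1$ sign changes. ∎

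**Proposition 5.1.** *For $1\le k<n$, the orbit $\mathcal O_k$ is hyperbolic.*

*Proof.* We use the time scale of Eq. (1.2), with $\alpha=\tau+kT$. A $T$-periodic solution $v$ of the variational equation satisfies $\langle v\rangle=0$ and $Kv=v$. By Proposition 4.6, $v\in\mathbb Ru$.

Suppose that the multiplier $1$ is not algebraically simple. Then the variational equation has a solution $v(t)+tu(t)$ with $T$-periodic $v$. Substitution gives
$$\dot v(t)+y(t-\tau)v(t-\tau)=-u(t)-\alpha\dot u(t).$$
So $\langle v\rangle=0$ and $(I-K)v=-x-\alpha u$. Adding (3.5), we obtain
$$(I-K)(v+z)=-T\Big(k+\frac{d\tau}{dT}\Big)u .$$
As $I-\bar K$ is injective, $v+z\in\mathbb Ru$, and the left side vanishes. The right side does not, because $k\ge1$ and $d\tau/dT\ge0$. Hence the multiplier $1$ is simple.

The segments of $u$ have $V=2k+1$, so the multiplier $1$ belongs to $\mathcal G_k$. By Lemma 2.2, the other multiplier of $\mathcal G_k$ is positive, and no remaining multiplier has modulus $1$. ∎

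### 5.2. Connecting orbits

We return to Eq. (1.1).

**Proposition 5.2.** *Let $x$ be a nonzero solution with segments in $\mathcal A$. If $x(t)\to0$ as $t\to-\infty$, then $x_t\in\mathcal W^u(0)$ and $V(x_t)<2n$ for all $t$. If $x(t)\to0$ as $t\to\infty$, then $V(x_t)>2n$ for all $t$. Each limit set of $x$ is $\{0\}$ or one of the orbits $\mathcal O_k$.*

*Proof.* If $\alpha\ne\alpha_n$, then $0$ is hyperbolic. If $\alpha=\alpha_n$, then $0$ has a two-dimensional center manifold. The Hopf bifurcation is supercritical [5], so $0$ is asymptotically stable on this manifold. In either case, a solution tending to $0$ in backward time lies in $\mathcal W^u(0)$ and decays exponentially.

The bounds on $V$ now follow from Proposition 2.3. They exclude orbits homoclinic to $0$. The last assertion follows from the Poincaré–Bendixson theorem. ∎

For hyperbolic $0$, connections from $0$ to each Morse set were found by Fiedler and Mallet-Paret [6]. The following argument covers all $\alpha$.

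**Proposition 5.3.** *For $0\le k<n$, some solution with segments in $\mathcal W^u(0)$ tends to $\mathcal O_k$ as $t\to\infty$.*

*Proof.* Use the spaces of Lemma 2.2 for the linearization at $0$. For $1\le j\le n$, let $\mathcal W_j\subset\mathcal W^u(0)$ be the forward extension of the local strong unstable manifold tangent to $\mathcal E_j$. By Proposition 2.3, $V<2j$ on $\mathcal W_j\setminus\{0\}$.

We claim that $V\equiv2k+1$ along some nonzero orbit in $\mathcal W_{k+1}$. This is clear for $k=0$, so let $k\ge1$. Let $\Pi$ be the projection onto $\mathcal E_k$ along $\mathcal F_k$. By Lemma 2.2, $\Pi\varphi\ne0$ whenever $V(\varphi)<2k$.

Choose a small $(2k-1)$-sphere $S$ in $\mathcal W_k$ that $\Pi$ maps homeomorphically onto a sphere around $0$. It bounds a compact disc $D\subset\mathcal W_{k+1}\setminus\{0\}$. Suppose that $V$ eventually drops below $2k$ along every solution starting in $D$. By Lemma 2.1 and compactness, there is a time $t_0$ such that $V<2k$ on $\Phi(t_0,D)$.

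Then $\Pi\Phi(t_0,\cdot)|_S$ is null-homotopic in $\mathcal E_k\setminus\{0\}$. But the maps $\Pi\Phi(t,\cdot)|_S$, $0\le t\le t_0$, join it to $\Pi|_S$ within $\mathcal E_k\setminus\{0\}$, and $\Pi|_S$ has degree $\pm1$. This contradiction proves the claim.

As $2k+1<2n$, Proposition 5.2 shows that the orbit just found tends to a periodic orbit. By Lemma 2.1(ii), that periodic orbit is $\mathcal O_k$. ∎

*Proof of Theorem 1.2(ii).* It remains to count the unstable multipliers and to determine $\mathcal W^u(\mathcal O_0)$.

Let $k\ge1$, and let $x$ be the solution from Proposition 5.3. By hyperbolicity, there is a periodic solution $p$ with orbit $\mathcal O_k$ such that $x-p$ decays exponentially as $t\to\infty$. As $t\to-\infty$, we have $x_t\to0$ in $C^1$. So Lemma 2.1 gives $V(x_t-p_t)\le2k+1$ for all $t$.

If the nontrivial multiplier of $\mathcal G_k$ were larger than $1$, Proposition 2.3(i) would give $V(x_t-p_t)>2k+2$. Hence it is smaller than $1$. The unstable multipliers are therefore exactly the $2k$ multipliers of $\mathcal E_k$.

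A solution in $\mathcal W^u(\mathcal O_0)$ has $V\equiv1$. By Proposition 5.2, both of its limit sets equal $\mathcal O_0$. By Walther's theorem [26], the segments of the bounded solutions on $\mathbb R$ with $V\equiv1$, together with $0$, form an invariant set homeomorphic to a closed planar disc. A flow on such a disc has no orbit homoclinic to a periodic orbit. Hence $\mathcal W^u(\mathcal O_0)=\mathcal O_0$. ∎

### 5.3. The closure of $\mathcal W^u(0)$

*Proof of Theorem 1.2(iii).* The first equality follows from Proposition 5.2. Clearly $\overline{\mathcal W^u(0)}\subset\mathcal A$. So it remains to show that
$$\mathcal W^u(\mathcal O_k)\subset\overline{\mathcal W^u(0)}\qquad(0\le k<n).$$
For $k=0$, this follows from part (ii).

Let $k\ge1$, and let $x$ be the solution from Proposition 5.3. Choose $\kappa>0$ between the exponents of the spaces $\mathcal G_k$ and $\mathcal G_{k-1}$ of the equilibrium. Consider the solutions $v$ of the variational equation along $x$ for which $e^{-\kappa t}v(t)$ is bounded as $t\to-\infty$. By the roughness of exponential dichotomies, they form a space of dimension $2k$. Their segments are tangent to $\mathcal W^u(0)$. By Proposition 2.3(ii), the nonzero ones satisfy $V(v_t)<2k$ for all $t$.

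For large $t$, the segment $x_t$ lies on the local stable manifold of $\mathcal O_k$, which has codimension $2k$. A nonzero tangent vector of this manifold generates a solution of the variational equation that is bounded in forward time. By Proposition 2.3(i), such a vector has $V>2k$. So the segments $v_t$ form a complement of the tangent space.

Thus $\mathcal W^u(0)$ contains a $2k$-dimensional $C^1$-disc that meets the local stable manifold of $\mathcal O_k$ transversally. Move this disc along the semiflow into a Poincaré section at $\mathcal O_k$. By the inclination lemma [8], its iterates under the return map accumulate at every point of a local unstable manifold of the fixed point.

The set $\overline{\mathcal W^u(0)}$ therefore contains this local unstable manifold. Being positively invariant, it also contains the forward extension of the manifold, which is $\mathcal W^u(\mathcal O_k)$. ∎
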